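\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}

\title{\bf On the square root of the triangle diagram\\ and hyperscaling in percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

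\begin{document}
\maketitle

\begin{abstract}
We prove that in subcritical bond percolation on any transitive weighted graph, the susceptibility $\chi$ and the triangle diagram $\nabla$ satisfy $\frac{d}{d\beta}(\beta\chi)\ge \chi^2/(3\sqrt{\nabla\log 2\chi})$. This lowers the power of $\nabla$ in an inequality of Hutchcroft from $2$ to $1/2$, the smallest possible value. On unimodular graphs we also show that the tree-graph bound $\E|K|^2\le\chi^3$ can be reversed at the cost of $\sqrt\nabla$ and a logarithmic factor. We deduce that the decay of the critical two-point function determines the volume exponent. In particular, if the two-point function on $\Z^d$ has power-law decay $\|x\|^{-(d-2+\eta)+o(1)}$, then $\delta$ exists and equals the larger of its mean-field value $2$ and its hyperscaling value $(d+2-\eta)/(d-2+\eta)$.

The proofs rest on an exact identity that expresses a product of two connection probabilities through the exploration of a single cluster.
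\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A square-root differential inequality for the susceptibility}

The \emph{triangle diagram} measures how far percolation is from a branching process. Aizenman and Newman \cite{AN} and Barsky and Aizenman \cite{BA} showed that the critical exponents for the cluster volume take their mean-field values when this diagram is finite at criticality, and Hara and Slade \cite{HS} proved that it is finite in high dimensions. Our subject is what the diagram says about the model when it is large or divergent.

A \textbf{weighted graph} $G=(V,E,J)$ is a countable graph with edge weights $J_e\ge0$ that are summable at each vertex. We take $G$ to be connected and fix a vertex $o$. It is \textbf{transitive} if its weight-preserving automorphisms act transitively on $V$. A transitive weighted graph is \textbf{unimodular} if $\sum_xF(o,x)=\sum_xF(x,o)$ for every automorphism-invariant $F:V^2\to[0,\infty]$. This \textbf{mass-transport principle} holds for every translation-invariant model on $\Z^d$ and on every Cayley graph. Under $\P_\beta$ the edges are open independently with probabilities $p_e=1-e^{-\beta J_e}$. We write $K_v$ for the cluster of $v$, $K=K_o$, $\beta_c$ for the critical parameter, and $T_\beta(x,y)=\P_\beta(x\conn y)$. The \textbf{susceptibility} and the \textbf{triangle diagram} are
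\[
\chi_\beta=\E_\beta|K|\qquad\text{and}\qquad \nabla_\beta=\sum_{x,y\in V}T_\beta(o,x)T_\beta(x,y)T_\beta(y,o)\ge 1 .
\]
On a transitive weighted graph $\chi_\beta$ is finite and differentiable for $\beta<\beta_c$, and it diverges as $\beta\uparrow\beta_c$ if $\beta_c<\infty$; see \cite{AB,DCT} and \cite[Section 1.1]{Htri}.

Mean-field behaviour corresponds to the derivative of $\chi_\beta$ having order $\chi_\beta^2$. The main theorem of Hutchcroft \cite[Theorem 1.1]{Htri} bounds the deviation from this by a power of the triangle diagram: if $G$ is transitive and unimodular, with total weight $1$ at each vertex, then
\begin{equation}\label{eq:old}
\frac{d\chi_\beta}{d\beta}\ge\frac{\chi_\beta(\chi_\beta-\nabla_\beta)}{3\beta^2\nabla_\beta^2}\qquad\text{for }0<\beta<\beta_c .
\end{equation}
(Aizenman and Graham \cite{AG} had proved an inequality of this type for the Ising model.) We know of no later improvement of \eqref{eq:old} in this generality. Our first theorem replaces $\nabla_\beta^2$ by $\sqrt{\nabla_\beta}$, up to a logarithm, and does not assume unimodularity. Let $R_\beta$ be the least cardinality of a set $A\subseteq V$ for which
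\begin{equation}\label{eq:R}
\sum_{x,y\notin A}T_\beta(o,x)T_\beta(x,y)T_\beta(y,o)\le1 .
\end{equation}
This number is non-decreasing in $\beta$ and is finite whenever $\nabla_\beta$ is.

\begin{theorem}\label{thm:main}
Let $G$ be a transitive weighted graph and let $0<\beta<\beta_c$. Then
\begin{equation}\label{eq:main}
\frac{d}{d\beta}(\beta\chi_\beta)\ge\frac{\chi_\beta^2}{3\sqrt{\nabla_\beta\log(2\chi_\beta)}} .
\end{equation}
More precisely, $\frac{d}{d\beta}(\beta\chi_\beta)\ge\chi_\beta^2/\Lambda_\beta$, where
\[
\Lambda_\beta=\min\Bigl\{3\sqrt{\nabla_\beta\log(2\chi_\beta)},\ \ 40\sqrt{\nabla_\beta}\,\log(2+R_\beta),\ \ 4\nabla_\beta\log(4\nabla_\beta)\Bigr\}.
\]
\end{theorem}

The last two terms of the minimum stay bounded up to $\beta_c$ when $\nabla_{\beta_c}<\infty$. The power $1/2$ is optimal: for $a<1/2$, no inequality of the form \eqref{eq:main} with denominator $C\nabla_\beta^a(\log2\chi_\beta)^b$ and universal constants $b,C$ can hold (Example~\ref{ex:tree}).

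The theorem says that $-1/(\beta\chi_\beta)$ has derivative at least $1/(\beta^2\Lambda_\beta)$. Integration gives
\begin{equation}\label{eq:integrated}
\chi_\beta\le\frac1\beta\left[\int_\beta^{\beta_c}\frac{d\lambda}{\lambda^2\Lambda_\lambda}\right]^{-1}\qquad\text{for }0<\beta<\beta_c .
\end{equation}
This improves the logarithmic corrections of \cite[Corollary 1.6]{Htri}, where the factor $\kappa(t)$ below is $(\log t)^{2\alpha}$. The symbol $\preceq$ denotes an inequality that holds up to a constant factor for small $\eps$ or large $n$.

\begin{corollary}\label{cor:logs}
Let $G$ be a transitive weighted graph with $\beta_c<\infty$, and suppose that $\nabla_{\beta_c-\eps}\preceq(\log(1/\eps))^\alpha$ for some $\alpha>0$. Put $\kappa(t)=\min\{(\log t)^{(1+\alpha)/2},\,(\log t)^\alpha\log\log t\}$. Then
\[
\chi_{\beta_c-\eps}\preceq\frac{\kappa(1/\eps)}{\eps},\qquad
\P_{\beta_c}(|K|\ge n)\preceq\frac{\kappa(n)}{\sqrt n},\qquad
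\P_{\beta_c+\eps}(|K|=\infty)\preceq\kappa(1/\eps)\,\eps .
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:logs} given Theorem~\ref{thm:main}]
Restrict the integral in \eqref{eq:integrated} to $[\beta_c-\eps,\beta_c-\eps/2]$. The third term in $\Lambda$ gives $\chi_{\beta_c-\eps}\preceq\eps^{-1}(\log(1/\eps))^\alpha\log\log(1/\eps)$. In particular $\log(2\chi_{\beta_c-\eps})\preceq\log(1/\eps)$, so the first term gives $\chi_{\beta_c-\eps}\preceq\eps^{-1}(\log(1/\eps))^{(1+\alpha)/2}$.

For the other two bounds, rescale the weights to have sum $1$ at each vertex. Theorem 1.3 of \cite{Htri}, which builds on work of Dewan and Muirhead \cite{DM}, states that
\[
\P_{\beta_2}(|K|\ge n)\le\Bigl(\frac2n+\frac{4}{\beta_1}(\beta_2-\beta_1)^2\Bigr)\chi_{\beta_1}\qquad\text{for }\beta_2\ge\beta_1>0 .
\]
Apply it once with $(\beta_1,\beta_2)=(\beta_c-n^{-1/2},\beta_c)$, and once with $(\beta_1,\beta_2)=(\beta_c-\eps,\beta_c+\eps)$ and $n\to\infty$.
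\end{proof}

\subsection{Other exponents via a reversed tree-graph inequality}

Passing from the susceptibility to the volume tail, as we just did, loses a power of the triangle diagram. We avoid this loss by estimating the second moment of the volume directly. The tree-graph inequalities \cite{AN} state that
\begin{equation}\label{eq:tree}
\E_\beta|K|^2\le\chi_\beta^3\qquad\text{and}\qquad\E_\beta|K|^3\le3\chi_\beta^5 .
\end{equation}
Our second theorem is a converse to the first of them.

\begin{theorem}\label{thm:reverse}
Let $G$ be a unimodular transitive weighted graph and let $0<\beta<\beta_c$. Then
\[
\E_\beta|K|^2\ge\frac{\chi_\beta^3}{24\sqrt{\nabla_\beta}\,(\log2\chi_\beta)^{3/2}} .
\]
\end{theorem}

The power of $\nabla_\beta$ is again optimal. The same argument works in the presence of an external field, where it yields a differential inequality in the field and hence a bound on the distribution of $|K|$. To make this bound useful when $\nabla_{\beta_c}=\infty$, we state it in terms of the \textbf{truncated triangle diagram}
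\[
\nabla_\beta(s)=\sum_{x,y\in V}T_\beta(o,x)T_\beta(x,y)T_\beta(y,o)\,\one\bigl(T_\beta(o,x)>s,\ T_\beta(o,y)>s\bigr).
\]

\begin{theorem}\label{thm:tail}
There is a universal constant $C$ such that, for every unimodular transitive weighted graph and all $0<\beta<\beta_c$, $n\ge2$ and $0\le s<1$,
\[
\P_\beta(n\le|K|\le2n)\le C\left[\nabla_\beta(s)^{1/4}\,\frac{(\log n)^{3/4}}{\sqrt n}+\sqrt{s\log n}\right].
\]
\end{theorem}

\begin{remark}
We expect that $\E_\beta|K|^2\ge c\chi_\beta^3/\sqrt{\nabla_\beta}$ with a universal $c>0$. By \eqref{eq:secondD} below, this would also remove the logarithm from \eqref{eq:main}. We have not been able to prove it. The logarithms do not affect power laws, but they matter at the upper-critical dimension. On $\Z^6$ one predicts $\alpha=8/7$ in Corollary~\ref{cor:logs}, with true corrections of order $(\log)^{2/7}$ \cite{EGG,Htri}. Under this hypothesis the corollary lowers the proven exponent from $16/7$ to $15/14$, which is still not sharp. For hierarchical and certain long-range models at their critical dimension, the exact correction to the volume tail is known by methods specific to those models \cite{Hvol,HIII}.
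\end{remark}

\subsection{About the proof}

We omit the subscript $\beta$ when it is fixed. For $f:V\to[0,\infty)$ and $A\subseteq V$ we write $f(A)=\sum_{x\in A}f(x)$ and
\[
\|f\|_T^2=\sum_{x,y\in V}f(x)T(x,y)f(y)=\E\sum_{C}f(C)^2,
\]
where the last sum runs over all clusters. The second expression shows that the Cauchy--Schwarz and triangle inequalities hold for $\|\cdot\|_T$. The square root in our theorems comes from the observation that
\[
\|T(v,\cdot)\|_T=\sqrt\nabla .
\]
Our first ingredient says that a cluster rarely carries $f$-mass much greater than $\|f\|_T$, even when it is biased by its size.

\begin{prop}\label{prop:pairing}
Let $G$ be a weighted graph, let $v\in V$, let $f:V\to[0,\infty)$, and let $0<\sigma<\infty$ satisfy $\sigma\ge\|f\|_T$. Then
\begin{equation}\label{eq:gauss}
\E\exp\Bigl(\frac{f(K_v)^2}{4\sigma^2}\Bigr)\le\sqrt2 .
\end{equation}
If $G$ is transitive and $\beta<\beta_c$, then also
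\begin{align}
\E\Bigl[|K_v|\exp\Bigl(\frac{f(K_v)^2}{4\sigma^2}\Bigr)\Bigr]&\le\sqrt2\Bigl(1+\frac{f(V)}{\sigma}\Bigr)\chi,\label{eq:gaussbiased}\\
\E\Bigl[|K_v|\exp\Bigl(\frac{f(K_v)}{2\sigma\sqrt\nabla}\Bigr)\Bigr]&\le e\chi .\label{eq:expbiased}
\end{align}
\end{prop}

These bounds are elementary consequences of the BK inequality \cite{BK}, and we prove them in Appendix~\ref{app}. The first is a percolation analogue of Newman's Gaussian inequality for ferromagnets \cite{New}, and we claim no priority for it. It is related to Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Hpow} and to Gladkov's three-point inequality \cite{Gla}, which suggested that $\sqrt\nabla$ is the right scale.

The second ingredient is the main one. The proof of \eqref{eq:old} cuts an open path at its last exit from an independent cluster and then applies a union bound \cite[Lemma 2.1]{Htri}. We replace this step by an identity. A superscript $H$ refers to percolation on a subgraph $H$, and we put
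\begin{equation}\label{eq:D}
D^H=\E^H|K|+\sum_{e}\sum_xp_e(1-p_e)\,\P^H(e\text{ is pivotal for }o\conn x).
\end{equation}

\begin{prop}\label{prop:limbs}
Let $H$ be a finite weighted graph containing $o$, not necessarily connected. There is a finite family of weights $\mu_i\ge0$, vertices $v_i$, and laws $\bP_i$ of a random vertex set $L$ such that the following hold, with $\psi_i(x)=\bP_i(x\in L)$.
\begin{enumerate}
\item[\rm(i)] Under $\bP_i$, the set $L$ is stochastically dominated by the cluster of $v_i$ in $H$.
\item[\rm(ii)] $\sum_i\mu_i\,\psi_i(x)\psi_i(y)=\P^H(x,y\in K)$ for all $x,y$.
\item[\rm(iii)] $\sum_i\mu_i\,\psi_i(x)\bP_i(x,y\in L)=T^H(o,x)T^H(x,y)$ for all $x,y$.
\item[\rm(iv)] $\sum_i\mu_i\le\E^H|K|$, $\ \sum_i\mu_i\bE_i|L|=D^H$, and $\ \sum_i\mu_i\bE_i|L|^2\le\E^H|K|^3$.
\end{enumerate}
\end{prop}

The index $i$ is a possible history of an edge-by-edge exploration of $K$, and $L$ is the set of vertices for which the next edge is pivotal. Identities (ii) and (iii) are martingale covariance formulas. Other uses of cluster explorations in a similar spirit include the two-ghost inequality \cite{Hloc}, which builds on \cite{AKN}, and the decision-tree arguments of \cite{DM,Gla}.

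Here is how the two propositions combine, ignoring logarithms and the passage to infinite volume. Summing (iii) over $x$ and $y$ and using Proposition~\ref{prop:pairing} gives
\[
\chi^2=\sum_i\mu_i\bE_i\bigl[|L|\,\psi_i(L)\bigr]\lesssim\sum_i\mu_i\|\psi_i\|_T\,\bE_i|L| .
\]
Since $\|\psi_i\|_T\le\sqrt\nabla$, Theorem~\ref{thm:main} follows from (iv) and Russo's formula. If we instead apply Cauchy--Schwarz, then (ii) evaluates both factors exactly and gives $\chi^4\lesssim\E\|\one_K\|_T^2\cdot\E|K|^2$. A second use of Proposition~\ref{prop:pairing} gives $\E\|\one_K\|_T^2\lesssim\chi\sqrt\nabla$, and hence Theorem~\ref{thm:reverse}.

\subsection{Applications to hyperscaling}

On $\Z^d$ the exponents $\eta$ and $\delta$ are defined, when they exist, by
\[
T_{\beta_c}(0,x)=\|x\|^{-(d-2+\eta)+o(1)}\qquad\text{and}\qquad\P_{\beta_c}(|K|\ge n)=n^{-1/\delta+o(1)} .
\]
Below the upper-critical dimension they are predicted to satisfy the \textbf{hyperscaling relation} $\delta=(d+2-\eta)/(d-2+\eta)$; see \cite[Chapter 9]{Gri}. Hutchcroft \cite{Hpow} proved that $\delta$ is always at least this value. The opposite inequality fails in high dimensions. It has been proved for planar models by Kesten \cite{Kes}, under an assumption on crossing probabilities by Borgs, Chayes, Kesten and Spencer \cite{BCKS}, and for hierarchical and effectively long-range models by Hutchcroft \cite{Hvol,HII}. Arguments based on two-arm estimates also turn two-point bounds into volume bounds \cite{Hloc,Hpow,Hsharp}, but with a loss in the exponent.

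Theorem~\ref{thm:tail} loses nothing in the exponent. The resulting relation needs no geometry and no assumption that exponents exist. Define
\[
q_*=\inf\Bigl\{q\ge1:\sum_{x\in V}T_{\beta_c}(o,x)^q<\infty\Bigr\},\qquad
\delta_*=\inf\Bigl\{\delta>0:\sup_{n\geq 1}n^{1/\delta}\,\P_{\beta_c}(|K|\ge n)<\infty\Bigr\},
\]
with $\inf\emptyset=\infty$.

\begin{theorem}\label{thm:hyper}
Let $G$ be an infinite unimodular transitive weighted graph with $\beta_c<\infty$. Then
\[
\delta_*=\max\{2,\ 2q_*-1\}.
\]
\end{theorem}

\begin{corollary}\label{cor:Zd}
Consider a translation-invariant model on $\Z^d$ with $\beta_c<\infty$. If $\eta$ exists and $d-2+\eta>0$, then $\delta$ exists and
\[
\delta=\max\Bigl\{2,\ \frac{d+2-\eta}{d-2+\eta}\Bigr\}.
\]
For nearest-neighbour percolation on $\Z^3$ we have $\delta_*=2q_*-1$ unconditionally, and $\delta=(5-\eta)/(1+\eta)$ if $\eta$ exists and exceeds $-1$.
\end{corollary}

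Thus this hyperscaling relation can fail only if $\delta$ takes its mean-field value. We do not prove that $\eta$ exists, or that $q_*$ is finite, for any new model. For the hierarchical lattice with long-range parameter $\alpha\in(d/3,d)$, the two-point estimate of \cite{Hhier} gives $q_*=d/(d-\alpha)$ and hence $\delta_*=(d+\alpha)/(d-\alpha)$. This agrees with the value found in \cite{Hvol}, whereas \eqref{eq:old} gave a weaker bound, and only for $\alpha<4d/11$ \cite[Theorem 4.1]{Htri}.

\section{The exploration identity and the differential inequality}

This section proves Proposition~\ref{prop:limbs}, deduces Theorem~\ref{thm:main}, and shows that the power $1/2$ is optimal.

\begin{proof}[Proof of Proposition~\ref{prop:limbs}]
We work in $H$ and omit the superscript. Let $\omega$ be the configuration. Write $\omega^e$ and $\omega_e$ for the configurations obtained from it by opening and by closing $e$.

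\medskip\noindent\emph{The exploration.}
Order the edges and set $A_0=\{o\}$. At step $t\ge1$, let $e_t$ be the first unqueried edge with exactly one endpoint in $A_{t-1}$, and let $v_t$ be its other endpoint. Query $e_t$, and set $A_t=A_{t-1}\cup\{v_t\}$ if it is open and $A_t=A_{t-1}$ otherwise. Stop when no such edge remains, after $N$ steps. Then $A_N=K$, and the queried open edges form a spanning tree of $K$. Let $\cF_t$ be generated by the first $t\wedge N$ queries and their answers. The event $\{t\le N\}$ is $\cF_{t-1}$-measurable, as are $e_t$ and $v_t$ on this event. Given $\cF_{t-1}$, the unqueried edges have their original product law.

For $1\le t\le N$ define
\[
L_t=K(\omega^{e_t})\setminus K(\omega_{e_t})\qquad\text{and}\qquad w_t=p_{e_t}(1-p_{e_t}).
\]
One endpoint of $e_t$ lies in $A_{t-1}\subseteq K(\omega_{e_t})$. Hence $L_t$ is the cluster of $v_t$ in $\omega_{e_t}$ if that cluster does not contain $o$, and is empty otherwise. Opening $e_t$ merges $L_t$ into the cluster of $o$ and changes no other cluster. We add a term $t=0$ by setting $L_0=K$, $v_0=o$ and $w_0=1$, with $\cF_{-1}$ trivial.

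An index $i$ is a pair consisting of a time $t\ge0$ and an atom $B\subseteq\{t\le N\}$ of $\cF_{t-1}$ with positive probability. We let $\mu_i=\P(B)w_t$ and $v_i=v_t$, and let $\bP_i$ be the law of $L_t$ given $B$. Write $\psi_t(x)=\P(x\in L_t\mid\cF_{t-1})$.

\medskip\noindent\emph{Proof of} (i).
This is trivial for $t=0$. For $t\ge1$, the set $L_t$ is contained in the cluster of $v_t$ in the subgraph induced by the complement of $A_{t-1}$. No edge of this subgraph was queried in the first $t-1$ steps, and the claim follows.

\medskip\noindent\emph{Proof of} (ii) \emph{and} (iii).
For a function $F$ of $\omega$, put $\Delta_tF=\E[F(\omega^{e_t})-F(\omega_{e_t})\mid\cF_{t-1}]$. For $1\le t\le N$,
\[
\E[F\mid\cF_t]-\E[F\mid\cF_{t-1}]=(\omega(e_t)-p_{e_t})\,\Delta_tF .
\]
If $F$ is a function of $K$ and $F'$ is arbitrary, then $\E[FF']=\E[F\,\E[F'\mid\cF_N]]$. Orthogonality of martingale increments therefore gives
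\begin{equation}\label{eq:cov}
\E[FF']=\E F\,\E F'+\E\sum_{t=1}^Nw_t\,\Delta_tF\,\Delta_tF' .
\end{equation}
Take $F=\one(x\in K)$, so that $\Delta_tF=\psi_t(x)$. The choice $F'=\one(y\in K)$ gives (ii), since $\E F\,\E F'$ is the term $t=0$.

For (iii), keep $F$ and take $F'=\one(x\conn y,\ x\notin K)$. Then $FF'=0$. Opening $e_t$ cannot increase $F'$, and it decreases $F'$ exactly when $x,y\in L_t$. Thus $\Delta_tF'=-\P(x,y\in L_t\mid\cF_{t-1})$, and \eqref{eq:cov} becomes
\[
\E\sum_{t=1}^Nw_t\,\psi_t(x)\,\P(x,y\in L_t\mid\cF_{t-1})=T(o,x)\bigl[T(x,y)-\P(x,y\in K)\bigr].
\]
The term $t=0$ equals $T(o,x)\P(x,y\in K)$. Adding it proves (iii).

\medskip\noindent\emph{Proof of} (iv).
Given $\cF_{t-1}$, the set $L_t$ is independent of $\omega(e_t)$. So for $k\in\{0,1,2\}$, with $0^0=1$,
\[
\sum_i\mu_i\bE_i|L|^k=\E|K|^k+\E\sum_{t=1}^N(1-p_{e_t})\,\omega(e_t)\,|L_t|^k .
\]
Exactly $|K|-1$ queried edges are open, and $L_t\subseteq K$ for each of them. The right side is therefore at most $\E|K|^{k+1}$, which gives the first and third claims. The set $L_t$ consists of the vertices $x$ for which $e_t$ is pivotal for $o\conn x$. Every open pivotal edge is queried, since it lies in every open spanning tree of $K$. Hence for $k=1$ the right side equals \eqref{eq:D}.
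\end{proof}

Now let $G$ be transitive and $0<\beta<\beta_c$. We write $H\uparrow G$ for a limit along an increasing sequence of finite subgraphs that contain $o$ and exhaust $G$, all coupled by restricting one configuration. Each cluster of $G$ almost surely contains finitely many open edges, so it agrees with the corresponding cluster of $H$ for all large $H$.

Let $D=D^G$ be defined by \eqref{eq:D}. We can write
\[
D^H=\E^H\Bigl[|K|+\sum_e(1-p_e)\,\#\{x:e\text{ is open and pivotal for }o\conn x\}\Bigr].
\]
The integrand is at most $|K|^2$, so $D^H\to D$ by \eqref{eq:tree} and dominated convergence. Russo's formula, in its form as an inequality for general increasing events \cite[Section 2.4]{Gri}, gives
\[
\frac{d\chi}{d\beta}\ge\sum_e\sum_xJ_e(1-p_e)\,\P(e\text{ is pivotal for }o\conn x).
\]
Since $p_e\le\beta J_e$, it follows that
\begin{equation}\label{eq:russo}
D\le\frac d{d\beta}(\beta\chi).
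\end{equation}
By (i) we have $\bE_i|L|\le\chi$, and summing (ii) gives $\sum_i\mu_i(\bE_i|L|)^2=\E^H|K|^2$. Combining these with (iv) and letting $H\uparrow G$, we obtain
\begin{equation}\label{eq:secondD}
\chi\le D\le\chi^2\qquad\text{and}\qquad\E|K|^2\le\chi D .
\end{equation}
(Inequalities like the last one were obtained by a different method in \cite{Hexp}.)

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $u=\chi^2/D$, so that $1\le u\le\chi$. By \eqref{eq:russo} it suffices to show that $u\le\Lambda$.

Fix a decomposition $T(o,\cdot)=f+g$ with $f,g\ge0$. For each $v$, transport it by an automorphism taking $o$ to $v$ to get $T(v,\cdot)=f_v+g_v$. Apply Proposition~\ref{prop:limbs} to a finite subgraph $H$, and let $\Q$ be the probability measure on pairs $(i,L)$ given by
\[
\Q[\Phi]=\frac1{D^H}\sum_i\mu_i\bE_i\bigl[|L|\,\Phi(i,L)\bigr].
\]
Sum (iii) over $x$ and $y$, and use the bound $\psi_i\le T(v_i,\cdot)$ from (i). This gives
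\begin{equation}\label{eq:Q1}
\frac1{D^H}\sum_{x,y}T^H(o,x)T^H(x,y)=\Q[\psi_i(L)]\le\Q[f_{v_i}(L)]+\Q[g_{v_i}(L)] .
\end{equation}
If the $\Phi_v$ are non-negative increasing functions of a vertex set, then (i) and the bound $\sum_i\mu_i\le\chi$ give
\[
\Q[\Phi_{v_i}(L)]\le\frac{\chi}{D^H}\,\sup_v\E\bigl[|K_v|\,\Phi_v(K_v)\bigr].
\]
We combine this with \eqref{eq:gaussbiased} for $f_v$, taking $\sigma=\sqrt\nabla\ge1$, and with \eqref{eq:expbiased} for $g_v$, taking $\sigma=\|g\|_T$ if $g\ne0$. Jensen's inequality then gives
\[
\Q[f_{v_i}(L)]\le2\sqrt{\nabla\log\frac{\sqrt2\,(1+f(V))\chi^2}{D^H}}\qquad\text{and}\qquad
\Q[g_{v_i}(L)]\le2\sqrt\nabla\,\|g\|_T\log\frac{e\chi^2}{D^H}.
\]
Substituting into \eqref{eq:Q1} and letting $H\uparrow G$, we find that
\begin{equation}\label{eq:master}
u\le2\sqrt{\nabla\log\bigl(\sqrt2\,(1+f(V))\,u\bigr)}+2\sqrt\nabla\,\|g\|_T\log(eu),
\end{equation}
where the first term may be omitted if $f=0$. We will also use the implication
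\begin{equation}\label{eq:solve}
u\le a\log(bu)\quad\Longrightarrow\quad u\le2a\log(2ab/e)\qquad(a,b>0),
\end{equation}
which follows from $\log(bu)\le\log(2ab/e)+u/(2a)$.

The three terms in $\Lambda$ come from three decompositions. If $g=0$, then $\sqrt2(1+f(V))u\le4\chi^2$, so \eqref{eq:master} gives $u\le3\sqrt{\nabla\log2\chi}$. If $f=0$, then $u\le2\nabla\log(eu)$, so \eqref{eq:solve} gives $u\le4\nabla\log(4\nabla)$.

Finally, let $f$ be the restriction of $T(o,\cdot)$ to a set of cardinality $R=R_\beta$ satisfying \eqref{eq:R}, and put $M=2+R$. Then $f(V)\le R$, $\|g\|_T\le1$ and $\sqrt\nabla\le\|f\|_T+\|g\|_T\le M$. Since $\sqrt2M\ge e$ and $u\ge1$, \eqref{eq:master} gives $u\le4\sqrt\nabla\log(\sqrt2Mu)$. By \eqref{eq:solve}, $u\le8\sqrt\nabla\log(8M^2)\le40\sqrt\nabla\log M$.
\end{proof}

To bound triangle diagrams we use the sum $\Theta(s)=\sum_xT(o,x)^{3/2}\one(T(o,x)>s)$.

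\begin{lemma}\label{lem:theta}
On a transitive weighted graph, $\nabla(s)\le2\Theta(s)^2$ for every $s\ge0$.
\end{lemma}

\begin{proof}
Write $a=T(o,x)$, $b=T(o,y)$ and $c=T(x,y)$, with $a,b>s$. If $c\le s$ then $abc\le(ab)^{3/2}$, so these terms contribute at most $\Theta(s)^2$. If $c>s$, use the AM--GM inequality $abc\le\frac13[(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}]$. By transitivity, each of the three products has sum at most $\Theta(s)^2$ over such pairs $(x,y)$.
\end{proof}

\begin{example}[The power $1/2$ is optimal]\label{ex:tree}
View the $3$-regular tree as the Cayley graph of $\Z*(\Z/2\Z)$. Choose weights so that, at $\beta=1$, the edges of the copies of $\Z$ are open with probability $p$ and the other edges with probability $r$. Suppose that $\lambda=(1+p)/(1-p)\ge5$ and $0<r<1/(\lambda-1)$. Summing over paths gives
\[
\chi=\frac{\lambda(1+r)}{1-r(\lambda-1)},\qquad\text{that is,}\qquad\frac1\chi=\frac{1-p}{1+p}-\frac r{1+r}.
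\]
The sum $\Theta(0)$ is given by the same formula with $p^{3/2}$ and $r^{3/2}$ in place of $p$ and $r$. Hence $\Theta(0)\le2\lambda/(1-\sqrt r)\le4\lambda$ and $\nabla\le32\lambda^2$. Differentiating $1/\chi$ at $\beta=1$, and using \eqref{eq:russo} and \eqref{eq:secondD}, we get
\[
\frac{\E|K|^2}{\chi^3}\le\frac1{\chi^2}\frac d{d\beta}(\beta\chi)\le\frac1\lambda+2(1-p)\log\frac1{1-p}+r\le C\,\frac{\log\lambda}{\lambda}.
\]
For any fixed $k>1$ we can choose $r$ so that $\chi=\lambda^k$. Letting $\lambda\to\infty$ shows that $\sqrt\nabla$ cannot be replaced by $C\nabla^a(\log2\chi)^b$ with $a<1/2$ in \eqref{eq:main} or in Theorem~\ref{thm:reverse}.
\end{example}

\section{The second moment and the distribution of the volume}

This section proves Theorems~\ref{thm:reverse} and~\ref{thm:tail}. Throughout, $G$ is transitive and $0<\beta<\beta_c$. For $h\ge0$ we write
\[
m_k=m_k(h)=\E\bigl[|K|^ke^{-h|K|}\bigr].
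\]
We first record how \eqref{eq:gauss} behaves under a change of measure.

\begin{lemma}\label{lem:tilt}
Let $L$ be a random set that is stochastically dominated by $K_v$ for some $v$. Let $Z\ge0$ be a random variable on the same probability space, with $0<\bE Z^2<\infty$. Then for every $f:V\to[0,\infty)$,
\[
\bE[Zf(L)]\le2\|f\|_T\,\bE Z\,\sqrt{\log\frac{\sqrt2\,\bE Z^2}{(\bE Z)^2}} .
\]
\end{lemma}

\begin{proof}
We may assume that $0<\|f\|_T<\infty$. Put $Y=f(L)^2/(4\|f\|_T^2)$, so that $\bE e^Y\le\sqrt2$ by \eqref{eq:gauss}. Let $\widehat\bE$ denote expectation under the law biased by $Z$. By Jensen's inequality,
\[
\widehat\bE Y=\widehat\bE\log\frac{e^Y}Z+\widehat\bE\log Z\le\log\frac{\sqrt2}{\bE Z}+\log\frac{\bE Z^2}{\bE Z}.
\]
The claim follows because $\widehat\bE f(L)\le2\|f\|_T(\widehat\bE Y)^{1/2}$.
\end{proof}

\begin{prop}\label{prop:field}
For every $h\ge0$,
\[
m_1^4\le4\,\E\bigl[\|\one_K\|_T^2e^{-h|K|}\bigr]\;m_2\log\frac{\sqrt2\,m_3}{m_2}.
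\]
\end{prop}

\begin{proof}
Let $H$ be a finite subgraph of $G$ containing $o$, and let $m_k^H$ be the analogue of $m_k$ in $H$. The norm $\|\cdot\|_T$ always refers to $G$. Let $\cG$ be a ghost field: a random set, independent of $\omega$, that contains each vertex of $H$ independently with probability $1-e^{-h}$. Let $U$ be the set of vertices whose cluster in $H$ avoids $\cG$.

The event $\{U=W\}$ does not depend on the edges with both endpoints in $W$. Given this event, the configuration on the induced subgraph $H[W]$ therefore has its original law, and the edges leaving $W$ are closed. Hence for every function $\phi$,
\begin{equation}\label{eq:average}
\sum_{W\ni o}\P(U=W)\,\E^{H[W]}\phi(K)=\E^H\bigl[\phi(K)e^{-h|K|}\bigr].
\end{equation}
Set $T^{H[U]}(x,y)=0$ unless $x,y\in U$. In the same way, the expectation of $T^{H[U]}(x,y)$ is
\[
\tau^H(x,y)=\E^H\bigl[\one(y\in K_x)e^{-h|K_x|}\bigr].
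\]
Each $T^{H[U]}(x,y)$ is a decreasing function of $(\omega,\cG)$, so Harris's inequality gives
\begin{equation}\label{eq:harris}
\E\bigl[T^{H[U]}(o,x)\,T^{H[U]}(x,y)\bigr]\ge\tau^H(o,x)\,\tau^H(x,y).
\end{equation}

Apply Proposition~\ref{prop:limbs} to $H[W]$ for each $W\ni o$, multiply the resulting weights by $\P(U=W)$, and merge these families into one. Put $a_i=\bE_i|L|$ and $b_i=\bE_i|L|^2$, and discard the indices with $a_i=0$. By (ii), (iv) and \eqref{eq:average},
\begin{equation}\label{eq:sums}
\sum_i\mu_ia_i^2=m_2^H,\qquad\sum_i\mu_i\|\psi_i\|_T^2=\E^H\bigl[\|\one_K\|_T^2e^{-h|K|}\bigr],\qquad\sum_i\mu_ib_i\le m_3^H .
\end{equation}
The middle identity comes from multiplying (ii) by $T(x,y)$ and summing. Now use (iii) with \eqref{eq:harris}, then Lemma~\ref{lem:tilt} with $Z=|L|$ and $f=\psi_i$, and then Cauchy--Schwarz:
\begin{align*}
\sum_{x,y}\tau^H(o,x)\tau^H(x,y)&\le\sum_i\mu_i\bE_i\bigl[|L|\,\psi_i(L)\bigr]
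\le2\sum_i\mu_i\|\psi_i\|_T\,a_i\sqrt{\log\frac{\sqrt2\,b_i}{a_i^2}}\\
&\le2\Bigl(\sum_i\mu_i\|\psi_i\|_T^2\Bigr)^{1/2}\Bigl(\sum_i\mu_ia_i^2\log\frac{\sqrt2\,b_i}{a_i^2}\Bigr)^{1/2}.
\end{align*}
By \eqref{eq:sums} and Jensen's inequality for the probability weights $\mu_ia_i^2/m_2^H$, the last sum is at most $m_2^H\log(\sqrt2\,m_3^H/m_2^H)$. Thus
\[
\Bigl(\sum_{x,y}\tau^H(o,x)\tau^H(x,y)\Bigr)^2\le4\,\E^H\bigl[\|\one_K\|_T^2e^{-h|K|}\bigr]\,m_2^H\log\frac{\sqrt2\,m_3^H}{m_2^H}.
\]
Let $H\uparrow G$. The lower limit of the left side is at least $m_1^4$, by Fatou's lemma and transitivity. The expectations on the right converge, because their integrands are bounded by $|K|^3$.
\end{proof}

The next lemma is the only place where we use unimodularity.

\begin{lemma}\label{lem:energy}
If $G$ is unimodular, then for all $h,s\ge0$,
\[
\E\bigl[\|\one_K\|_T^2e^{-h|K|}\bigr]\le2m_1\sqrt{\nabla(s)\log\frac{\sqrt2\,m_2}{m_1^2}}+s\,m_2 .
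\]
\end{lemma}

\begin{proof}
Apply the mass-transport principle to $F(w,x)=\E[\one(w\conn x)\,e^{-h|K_x|}\sum_{y\in K_x}T(x,y)]$. It gives
\[
\E\bigl[\|\one_K\|_T^2e^{-h|K|}\bigr]=\E\Bigl[|K|e^{-h|K|}\sum_{y\in K}T(o,y)\Bigr].
\]
The vertices $y$ with $T(o,y)\le s$ contribute at most $sm_2$. For the others, apply Lemma~\ref{lem:tilt} with $f(y)=T(o,y)\one(T(o,y)>s)$ and $Z=|K|e^{-h|K|}$. Here $\|f\|_T^2=\nabla(s)$, $\E Z=m_1$ and $\E Z^2\le m_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reverse}]
Take $h=s=0$. By \eqref{eq:tree} and the bound $m_2\ge\chi^2$, we have $\log(\sqrt2m_2/m_1^2)\le\log2\chi$ and $\log(\sqrt2m_3/m_2)\le3\log2\chi$. Proposition~\ref{prop:field} and Lemma~\ref{lem:energy} now give
\[
\chi^4\le24\,\chi\sqrt\nabla\,(\log2\chi)^{3/2}\,\E|K|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Put $\ell=7\log n$, $a=16\ell^{3/2}\sqrt{\nabla(s)}$ and $b=\sqrt{8s\ell}$. Since $xe^{-x/n}\ge2ne^{-2}$ for $n\le x\le2n$, it suffices to prove that
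\begin{equation}\label{eq:m1}
m_1(1/n)\le\max\bigl\{\sqrt{2an},\ 4bn\bigr\}.
\end{equation}
We have $\nabla(s)\ge1$ because $s<1$, so we may assume that $m_1(1/n)\ge1$.

Let $h\in[1/(2n),1/n]$. Then $1\le m_1\le m_2\le m_3\le(3/(eh))^3\le11n^3$. The logarithms in Proposition~\ref{prop:field} and Lemma~\ref{lem:energy} are therefore at most $\log(16n^3)\le\ell$, and these two results give
\[
m_1^4\le8\ell^{3/2}\sqrt{\nabla(s)}\,m_1m_2+4s\ell\,m_2^2=\tfrac12a\,m_1m_2+\tfrac12b^2m_2^2 .
\]
Hence $m_1^3\le am_2$ or $m_1^2\le bm_2$. Since $dm_1/dh=-m_2$, in both cases
\[
\frac d{dh}\Bigl[\frac a{2m_1^2}+\frac b{m_1}\Bigr]=\frac{am_2}{m_1^3}+\frac{bm_2}{m_1^2}\ge1 .
\]
Integrating over $[1/(2n),1/n]$ shows that the bracket is at least $1/(2n)$ at $h=1/n$. One of its two terms is then at least $1/(4n)$, which proves \eqref{eq:m1}.
\end{proof}

\section{Applications to hyperscaling}

In this section $G$ is an infinite unimodular transitive weighted graph with $\beta_c<\infty$. We begin with the new half of Theorem~\ref{thm:hyper}, in quantitative form.

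\begin{prop}\label{prop:upper}
Let $q>3/2$, and suppose that $\#\{x:T_{\beta_c}(o,x)>s\}\le Ms^{-q}$ for all $s>0$. Then there is a constant $C=C(M,q)$ such that
\[
\P_{\beta_c}(|K|\ge n)\le C\,n^{-1/(2q-1)}(\log n)^{3/4}\qquad\text{for all }n\ge2 .
\]
\end{prop}

\begin{proof}
Constants in this proof depend only on $M$ and $q$. Let $\beta<\beta_c$. A dyadic decomposition gives
\[
\Theta_\beta(s)\le\sum_{k\ge0}(2^{k+1}s)^{3/2}M(2^ks)^{-q}\le Cs^{3/2-q},
\]
so $\nabla_\beta(s)\le Cs^{3-2q}$ by Lemma~\ref{lem:theta}. For $s=n^{-2/(2q-1)}$ we have $s^{(3-2q)/4}n^{-1/2}=\sqrt s$. Theorem~\ref{thm:tail} therefore gives
\[
\P_\beta(n\le|K|\le2n)\le Cn^{-1/(2q-1)}(\log n)^{3/4}.
\]
Since $K$ is finite almost surely, summing over $n,2n,4n,\ldots$ gives a bound of the same form on $\P_\beta(|K|\ge n)$. The event $\{|K|\ge n\}$ is always witnessed by finitely many open edges, so its probability is left-continuous in $\beta$. Let $\beta\uparrow\beta_c$.
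\end{proof}

The lower bounds on $\delta_*$ are known: $\delta_*\ge2$ goes back to \cite{AB}, and $\delta_*\ge2q_*-1$ follows from \cite[Section 2]{Hpow}. We include short proofs, since Corollary~\ref{cor:Zd} needs estimates at every scale. Define
\[
\zeta(r)=\E_{\beta_c}\bigl[|K|\wedge r\bigr]\qquad\text{and}\qquad S(N)=\sup_{|A|\le N}\sum_{x\in A}T_{\beta_c}(o,x).
\]

\begin{lemma}\label{lem:lower}
For all integers $n,N\ge1$,
\[
\zeta(n)\ge\tfrac34\sqrt n\qquad\text{and}\qquad S(N)\le2\,\zeta\Bigl(2\sqrt{NS(N)\log(4N)}\Bigr).
\]
\end{lemma}

\begin{proof}
Choose $\beta<\beta_c$ with $\chi_\beta=\sqrt n$. Since $x\wedge n\ge x-x^2/(4n)$, the bound \eqref{eq:tree} gives $\zeta(n)\ge\chi_\beta-\chi_\beta^3/(4n)=\frac34\sqrt n$.

For the second claim, work at $\beta_c$. Let $|A|\le N$ and $r=2\sqrt{NS(N)\log(4N)}$. Transitivity gives $\|\one_A\|_T^2\le NS(N)$, so $\P(|K\cap A|\ge r)\le\sqrt2/(4N)$ by \eqref{eq:gauss}. Hence $\E|K\cap A|\le\zeta(r)+1/2$. Take the supremum over $A$ and use $S(N)\ge1$.
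\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
If $q>\max\{3/2,q_*\}$, then the hypothesis of Proposition~\ref{prop:upper} holds by Markov's inequality. Hence $\delta_*\le\max\{2,2q_*-1\}$.

Conversely, suppose that $\P_{\beta_c}(|K|\ge n)\le Cn^{-1/\delta}$ for all $n$. The first bound of Lemma~\ref{lem:lower} forces $\delta\ge2$, and so $\zeta(r)\le C'r^{1-1/\delta}$. The second bound then rearranges to
\[
S(N)\le C''\bigl(N\log(4N)\bigr)^{(\delta-1)/(\delta+1)} .
\]
If $N$ vertices satisfy $T_{\beta_c}(o,x)>s$, then $Ns\le S(N)$. There are therefore at most $s^{-(\delta+1)/2-o(1)}$ such vertices as $s\downarrow0$, and $q_*\le(\delta+1)/2$. Taking the infimum over $\delta$ gives $\delta_*\ge\max\{2,2q_*-1\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Zd}]
Put $q=d/(d-2+\eta)$ and $\delta=\max\{2,2q-1\}$, which is the value in the statement. Since $q_*=\max\{1,q\}$, Theorem~\ref{thm:hyper} gives $\P_{\beta_c}(|K|\ge n)\le n^{-1/\delta+o(1)}$, and hence $\zeta(n)\le n^{1-1/\delta+o(1)}$.

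We claim that $\zeta(n)\ge n^{1-1/\delta-o(1)}$ as well. If $q\le3/2$, this is the first bound of Lemma~\ref{lem:lower}. If $q>3/2$, then $S(N)=N^{1-1/q+o(1)}$, and the second bound reads
\[
\zeta\bigl(N^{1-1/(2q)+o(1)}\bigr)\ge N^{1-1/q-o(1)} .
\]
The claim follows because $\zeta$ is non-decreasing and $(2q-2)/(2q-1)=1-1/\delta$. For each fixed $\eps>0$ we now have
\[
\P_{\beta_c}(|K|\ge n)\ge\frac{\zeta(n^{1+\eps})-\zeta(n)}{n^{1+\eps}}\ge n^{-(1+\eps)/\delta-o(1)} .
\]
Since $\eps$ is arbitrary, $\P_{\beta_c}(|K|\ge n)=n^{-1/\delta+o(1)}$.

Finally, consider the nearest-neighbour model on $\Z^3$. By \cite{DCT}, for every finite set $A\ni0$, the sum of $p_eT_{\beta_c}(0,x)$ over the edges $e=\{x,y\}$ with $x\in A$ and $y\notin A$ is at least $1$. Applying this to boxes gives $\sum_{\|x\|_\infty=r}T_{\beta_c}(0,x)\ge1/6$ for every $r$, so $S(N)\ge cN^{1/3}$. On the other hand, H\"older's inequality gives $S(N)\le C_qN^{1-1/q}$ for every $q>q_*$. Thus $q_*\ge3/2$, and the maximum in Theorem~\ref{thm:hyper} is attained by its second term.
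\end{proof}

\appendix

\section{Pairing points in a cluster}\label{app}

Here we prove Proposition~\ref{prop:pairing}. We use the BK inequality \cite{BK} in the following form: the probability that given pairs $(x_1,y_1),\ldots,(x_k,y_k)$ are joined by edge-disjoint open paths is at most $\prod_jT(x_j,y_j)$. Paths of length zero are allowed. We also need a standard fact from graph theory.

\begin{lemma}\label{lem:pair}
Any list of $2k$ vertices of a connected graph, with repetitions allowed, can be split into $k$ pairs that are joined by edge-disjoint paths.
\end{lemma}

\begin{proof}
Choose a pairing and connecting paths of least total length. Suppose that two of the paths share an edge. Label them as running from $a$ to $b$ and from $c$ to $d$, so that both cross this edge in the same direction. Deleting the edge from both leaves a walk from $a$ to $c$ and a walk from $b$ to $d$. These have smaller total length, a contradiction.
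\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairing}]
Write $c_k=(2k)!/(2^kk!)$ for the number of pairings of $2k$ objects. From $\sum_kc_kz^k/k!=(1-2z)^{-1/2}$ we get
\begin{equation}\label{eq:series}
\sum_{k\ge0}\frac{c_k}{4^kk!}=\sqrt2\qquad\text{and}\qquad\sum_{k\ge0}\frac{2k\,c_k}{4^kk!}=\sqrt2 .
\end{equation}

\noindent\emph{Proof of \eqref{eq:gauss}.}
By Lemma~\ref{lem:pair} and the BK inequality,
\begin{equation}\label{eq:wick}
\P(x_1,\ldots,x_{2k}\text{ lie in one cluster})\le\sum_{\pi}\prod_{\{a,b\}\in\pi}T(x_a,x_b),
\end{equation}
where $\pi$ runs over the pairings of $\{1,\ldots,2k\}$. Multiplying by $\prod_af(x_a)$ and summing gives $\E f(K_v)^{2k}\le c_k\sigma^{2k}$. The claim follows from \eqref{eq:series}.

\medskip\noindent\emph{Proof of \eqref{eq:gaussbiased}.}
Apply \eqref{eq:wick} to the $2k+2$ points $v,y,x_1,\ldots,x_{2k}$. Multiply by $\prod_af(x_a)$ and sum over $y$ and the $x_a$. The $c_k$ pairings that match $v$ with $y$ each contribute at most $\chi\sigma^{2k}$. The other $2kc_k$ pairings each contribute at most $Tf(v)\cdot\chi f(V)\cdot\sigma^{2k-2}$. By Cauchy--Schwarz, $Tf(v)\le\|\one_{\{v\}}\|_T\|f\|_T\le\sigma$. Therefore
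\[
\E\bigl[|K_v|f(K_v)^{2k}\bigr]\le c_k\sigma^{2k}\chi\Bigl(1+2k\,\frac{f(V)}\sigma\Bigr),
\]
and the claim follows from \eqref{eq:series}.

\medskip\noindent\emph{Proof of \eqref{eq:expbiased}.}
Put $g=f/(2\sigma\sqrt\nabla)$. Then $\|g\|_T\le1/2$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:half}
T^2g(z)\le\|T(z,\cdot)\|_T\,\|g\|_T\le\tfrac12\qquad\text{for every }z\in V,
\end{equation}
where $T^2$ is the matrix square.

Suppose that $y,x_1,\ldots,x_k\in K_v$, and fix a simple open path $\gamma$ from $v$ to $y$. Delete the edges of $\gamma$ from the cluster. Each remaining component contains a vertex of $\gamma$. In each component, apply Lemma~\ref{lem:pair} to the points $x_a$ that it contains, adding one vertex of $\gamma$ if their number is odd. This matches $2l$ of the points with each other. It joins the other $j=k-2l$ points to vertices $z_1,\ldots,z_j$ of $\gamma$, which we list in their order along $\gamma$. All these paths, together with the $j+1$ segments into which the $z_a$ cut $\gamma$, are edge-disjoint.

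There are $k!/(2^ll!)$ ways to choose an ordered list of $j$ indices and a pairing of the rest. With $z_0=v$, a union bound and the BK inequality give
\[
\E\bigl[|K_v|g(K_v)^k\bigr]\le\sum_{j+2l=k}\frac{k!}{2^ll!}\,\|g\|_T^{2l}\sum_{z_1,\ldots,z_j,y}\Bigl[\prod_{a=1}^jT(z_{a-1},z_a)\,Tg(z_a)\Bigr]T(z_j,y).
\]
Summing over $y,z_j,\ldots,z_1$ in that order and using \eqref{eq:half}, we see that the inner sum is at most $2^{-j}\chi$. Dividing by $k!$ and summing over $k$ gives
\[
\E\bigl[|K_v|e^{g(K_v)}\bigr]\le2\chi\,e^{\|g\|_T^2/2}\le2e^{1/8}\chi\le e\chi .\qedhere
\]
\end{proof}

\end{document}
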